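\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ddbar}{\overline\partial}
\newcommand{\pr}{\partial}
\newcommand{\ol}{\overline}
\newcommand{\Td}{\widetilde}
\newcommand{\bo}{{\bar1}}
\newcommand{\Pa}{\mathrm P}
\newcommand{\cP}{\hat{\mathcal P}}
\newcommand{\cH}{\mathcal H}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\abs}[1]{\vert#1\vert}
\newcommand{\ip}[2]{(\,#1\,|\,#2\,)}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Spec}{Spec}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[CR Paneitz operators and embeddability]{On CR Paneitz operators, CR pluriharmonic functions and embeddability}
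\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a compact orientable strongly pseudoconvex CR manifold of dimension three, not assumed to be embeddable, with CR Paneitz operator $\Pa$ and pseudohermitian torsion $A$. We prove the following. (I) The spectrum of $\Pa$ lies in $[-\frac14\max\abs A^2,\infty[$ and has a gap to the right of $0$. The spectral projection of $]-\infty,0]$ is a complex Fourier integral operator, and the $L^2$ CR pluriharmonic functions have finite codimension in $\Ker\Pa$. (II) $X$ is embeddable if and only if $\Pa\geq0$, and if and only if $\Pa$ has closed range. No curvature hypothesis is needed. (III) If $X$ is not embeddable, $\Pa$ has infinitely many negative eigenvalues. They tend to $0$ at a rate given by the small eigenvalues of the Kohn Laplacian. (IV) The constant $\frac14$ is optimal, and the codimension in (I) can be arbitrarily large.
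\end{abstract}

\maketitle \tableofcontents

\section{Introduction and statement of the main results}\label{s-intro}

Let $(X,T^{1,0}X)$ be a compact connected orientable strongly pseudoconvex CR manifold of dimension three, and let $\Pa$ be its CR Paneitz operator. For embeddable $X$, Hsiao \cite[Theorem 1.2]{Hs} proved that $\Pa$ is self-adjoint with closed range, and that its partial inverse gains two derivatives. He also proved that the projection onto $\Ker\Pa$ is a Fourier integral operator with complex phase, equal modulo a smoothing operator to the projection onto the CR pluriharmonic functions. Still for embeddable $X$, Takeuchi showed that $\Pa\geq0$ and that $\Ker\Pa$ contains only CR pluriharmonic functions \cite{T20}, and he extended Hsiao's analysis to higher dimensions \cite{T23}.

In dimension three, however, embeddability is a strong restriction. Without it, Takeuchi proved that $\Pa$ is self-adjoint with discrete spectrum away from $0$ \cite{T24}, and that $\Pa$ is bounded below \cite{T26}. Chanillo, Chiu and Yang \cite{CCY} proved that $\Pa\geq0$ implies embeddability, provided that the Webster curvature is positive. On the Rossi spheres \cite{T24}, and on the positively curved non-embeddable tori of Ho and Takeuchi \cite{HT}, $\Pa$ has infinitely many negative eigenvalues and its range is not closed \cite{T26}. These results leave the following questions.

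(I) Does $\Pa\geq0$ imply embeddability with no assumption on the curvature? This is Problem 4.5 of \cite{T25}.

(II) Can Hsiao's theorem hold on some non-embeddable manifold? What replaces it in general?

(III) How does the spectrum of $\Pa$ behave on the two sides of $0$?

(IV) Does $\Ker\Pa$ always consist of CR pluriharmonic functions, at least up to a finite dimensional space? Compare question (III) of \cite{Hs}.

We answer these four questions for every $X$. To state the results we fix some notation; further conventions are in section~\ref{s-prelim}.

Fix a contact form $\theta$ with positive Levi form. We use local coframes with $d\theta=i\theta^1\wedge\theta^\bo$, and subscripts denote Tanaka--Webster covariant derivatives. Let $A_{11}$ be the torsion, $\abs A=\abs{A_{11}}$, and let $R$ be the Webster curvature. The inner product $\ip\cdot\cdot$ and the norm $\norm\cdot$ of $L^2(X)$ are taken with respect to $\theta\wedge d\theta$, and functions are complex valued. Put
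\begin{equation}\label{e-def}
\begin{split}
&\Box_bu=-u_{\bo1},\qquad P_1u=u_{\bo11}+iA_{11}u_\bo,\qquad P_\bo u=u_{1\bo\bo}-iA_{\bo\bo}u_1,\\
&\Pa u=(P_1u)_{,\bo}=(P_\bo u)_{,1}.
\end{split}
\end{equation}
The operator $\Pa$ is real, and it is self-adjoint on $\Dom\Pa=\{u\in L^2(X);\,\Pa u\in L^2(X)\}$ by \cite{T24}. Let $E$ be its spectral measure and put
\[
\Pi=E(\{0\}),\qquad\Pi_{\leq0}=E(]-\infty,0]),\qquad N=\int_{]0,\infty[}t^{-1}\,dE(t).
\]
Let $\cP=\{u\in L^2(X);\,P_1u=P_\bo u=0\}$, the equations being understood in the sense of distributions. By Lee \cite{Lee}, the smooth real elements of $\cP$ are exactly the CR pluriharmonic functions. Let $\cP_0$ be the closure of $\Ker\ddbar_b+\Ker\pr_b$, where the kernels are taken in $L^2(X)$. Then $\cP_0\subset\cP\subset\Ker\Pa$. Let $\tau$ and $\tau_0$ be the orthogonal projections onto $\cP$ and $\cP_0$.

Our first result is the form that Hsiao's theorem takes on an arbitrary $X$.

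\begin{thm}\label{t-main}
The following hold whether or not $X$ is embeddable.
\begin{enumerate}
\item[(i)] $\Spec\Pa\subset[-\frac14\max_X\abs A^2,\infty[$, and $\Spec\Pa\cap\,]0,\delta]=\emptyset$ for some $\delta>0$.
\item[(ii)] $\Pa N+\Pi_{\leq0}=I$ and $\Pa\Pi_{\leq0}$ is smoothing. For every $s\in\R$, the operators
\[\Pi_{\leq0}:H^s(X)\to H^s(X),\qquad N:H^s(X)\to H^{s+2}(X)\]
are continuous. The kernel of $\Pi_{\leq0}$ is smooth off the diagonal, and near each point of the diagonal
\begin{equation}\label{e-fio}
\Pi_{\leq0}(x,y)\equiv\int_0^\infty e^{i\varphi(x,y)t}a(x,y,t)\,dt+\int_0^\infty e^{-i\ol\varphi(x,y)t}\,\ol a(x,y,t)\,dt,
\end{equation}
where $\varphi$ and $a$ are the Szeg\H o phase and symbol of Theorem~\ref{t-kohn}.
\item[(iii)] $\Pi-\tau$ and $\Pi-\tau_0$ have finite rank. In particular, $\Ker\Pa$ is the direct sum of $\cP$ and a finite dimensional space.
\end{enumerate}
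\end{thm}

\begin{rem}
If $X$ is embeddable, then $\Pi_{\leq0}=\Pi$ and $N$ is the partial inverse of $\Pa$. In that case $\cP$ and $\cP_0$ are the closures of their smooth elements, which is how they are defined in \cite{Hs}. In general the definition by distributions is necessary for (iii); see Theorem~\ref{t-ex}(iv).
\end{rem}

Our second result says that Hsiao's theorem, as originally stated, characterizes embeddability.

\begin{thm}\label{t-equiv}
The following conditions are equivalent.
\begin{enumerate}
\item[(a)] $X$ is CR embeddable in some $\C^n$.
\item[(b)] $\Pa\geq0$.
\item[(c)] $\Pa$ has finitely many negative eigenvalues, counted with multiplicity.
\item[(d)] $\Pa$ has $L^2$ closed range.
\item[(e)] There are $m\geq0$ and $C>0$ such that $\norm u_{-m}\leq C\norm{\Pa u}_m$ for all smooth $u\perp\Ker\Pa$.
\item[(f)] Modulo a smooth kernel, $\Pi(x,y)$ is the Fourier integral kernel in \eqref{e-fio}.
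\end{enumerate}
\end{thm}

That (a) implies the other conditions is due to Hsiao \cite{Hs} and Takeuchi \cite{T20}. The converse implications are what we prove here.

When $X$ is not embeddable, we compare the negative spectrum of $\Pa$ with the spectrum of $\Box_b$. Let $-\mu_1\leq-\mu_2\leq\cdots<0$ be the negative eigenvalues of $\Pa$, and let $\lambda_1\geq\lambda_2\geq\cdots>0$ be the eigenvalues of $\Box_b$ in $]0,1]$. Both are repeated according to multiplicity.

\begin{thm}\label{t-eigen}
Suppose that $X$ is not embeddable. Then both sequences are infinite, and $\mu_j=O(j^{-m})$ for every $m$. Moreover, there is an integer $d\geq0$ such that, for every $\varepsilon\in\,]0,1[$ and some $C_\varepsilon>0$,
\begin{equation}\label{e-eigen}
\lambda_{j+d}\leq\mu_{2j}\leq C_\varepsilon\lambda_{j-d}^{1-\varepsilon},\qquad j>d.
\end{equation}
\end{thm}

Epstein \cite{Ep} deduced from the relative index conjecture, which he proved, that the embeddable deformations of an embeddable structure form a closed set in the $C^\infty$ topology. Theorem~\ref{t-equiv} gives closedness in the $C^1$ topology, and the contact distribution may vary.

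\begin{cor}\label{c-closed}
If a smooth strongly pseudoconvex CR structure on $X$ is a $C^1$ limit of smooth embeddable strongly pseudoconvex CR structures, then it is embeddable.
\end{cor}

The proofs start from the Bochner formula of \cite{CCY}. In \cite{CCY} and \cite{HT}, the Hessian term of this formula is discarded and the sign comes from the curvature. We keep the Hessian term. On the low energy space of $\Box_b$ it gives a subelliptic estimate for $\ddbar_bf$. By compactness it then dominates the curvature and the torsion on a subspace of finite codimension (Proposition~\ref{p-key}).

\subsection{Sharpness}
The next theorem shows that Theorem~\ref{t-main} cannot be improved in several natural directions. In particular, Takeuchi's description of $\Ker\Pa$ in \cite{T20} fails without embeddability.

\begin{thm}\label{t-ex}
\begin{enumerate}
\item[(i)] The constant $\frac14$ in Theorem~\ref{t-main} cannot be decreased, even for small deformations of the standard sphere.
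\item[(ii)] For every $m$, there is a real analytic strongly pseudoconvex CR structure on the three-torus such that $\Ker\Pa$ contains $2m$ smooth functions which are linearly independent modulo $\cP$.
\item[(iii)] There is a real analytic $X$ for which neither $\Pi-\tau$ nor $\Pi-\tau_0$ is smoothing.
\item[(iv)] There is a real analytic $X$ for which $\Ker\ddbar_b$ is infinite dimensional, while $\cP\cap H^1(X)$ consists of the constants. On this $X$, none of $\Pi$, $\tau$, $\tau_0$ maps $C^\infty(X)$ into $H^1(X)$.
\end{enumerate}
\end{thm}

\section{Preliminaries}\label{s-prelim}

We write $\norm\cdot_s$ for the norm of the ordinary Sobolev space $H^s$, and $F\equiv G$ if $F-G$ is smoothing. The conjugate of an operator $F$ is $\ol Fu=\ol{F\ol u}$. Integrals of functions on $X$ are taken against $\theta\wedge d\theta$. For $u\in\Dom\Pa$ we put
\[q(u)=\ip{\Pa u}u.\]

Let $\Psi^m_H$ be the space of Heisenberg pseudodifferential operators of order $m$ \cite{BG}. These spaces form a filtered algebra, stable under adjoints and conjugation, and $\bigcap_m\Psi_H^m$ is the space of smoothing operators. For $m\geq0$, an element of $\Psi_H^{-m}$ is a pseudodifferential operator of order $-\frac m2$ and type $(\frac12,\frac12)$. It therefore maps $H^s$ continuously to $H^{s+m/2}$ for all $s$.

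Let $(T,Z_1,Z_\bo)$ be the frame dual to $(\theta,\theta^1,\theta^\bo)$, with $T$ the Reeb field. The index $0$ refers to $T$. We have $d\theta^1=\theta^1\wedge\omega_1{}^1+A_{\bo\bo}\,\theta\wedge\theta^\bo$. For a function $u$ and a $(0,1)$ form $\alpha=\alpha_\bo\theta^\bo$, the commutation relations of \cite[\S2]{Lee} give
\begin{equation}\label{e-comm}
\begin{split}
&u_{1\bo}-u_{\bo1}=iu_0,\qquad u_{0\bo}-u_{\bo0}=A_{\bo\bo}u_1,\\
&\alpha_{\bo,\bo1}-\alpha_{\bo,1\bo}=-i\alpha_{\bo,0}+R\alpha_\bo.
\end{split}
\end{equation}
Consequently
\begin{equation}\label{e-pbar}
P_\bo u=u_{\bo1\bo}+iu_{\bo0}=2u_{\bo1\bo}-u_{\bo\bo1}+Ru_\bo.
\end{equation}
So each of $P_1$, $P_\bo$ and $\Pa$ is a differential operator applied to $\ddbar_bu=u_\bo\theta^\bo$. We normalize $\abs\alpha=\abs{\alpha_\bo}$, so that $\Box_b=\ddbar_b^*\ddbar_b$.

The first identity below is the integrated Bochner formula of \cite[Proposition 2.1]{CCY}.

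\begin{lem}\label{l-bochner}
For $f,g\in C^\infty(X)$,
\begin{align}
q(f)&=2\norm{\Box_bf}^2-\norm{f_{\bo\bo}}^2-\int R\abs{f_\bo}^2,\label{e-bochner}\\
\ip{\Pa f}{\ol g}&=\int\bigl(\Box_bf\cdot\Box_bg-iA_{11}f_\bo g_\bo\bigr).\label{e-cross}
\end{align}
\end{lem}

\begin{proof}
We have $q(f)=-\int P_\bo f\cdot\ol{f_\bo}$. Insert the last expression in \eqref{e-pbar} and integrate by parts to get \eqref{e-bochner}. Similarly $\ip{\Pa f}{\ol g}=-\int(f_{\bo11}+iA_{11}f_\bo)g_\bo$, and integrating the first term by parts gives \eqref{e-cross}.
\end{proof}

The next lemma is a variant of the formulas for $d^c_{\rm CR}$ in \cite{T20}. The form $\omega_u$ equals $\frac12du-id^c_{\rm CR}u$. Compactness is needed only for the last assertion.

\begin{lem}\label{l-omega}
For smooth $u$, there is a unique one-form $\omega_u$ which vanishes on $T^{1,0}X$, agrees with $du$ on $T^{0,1}X$, and satisfies $\theta\wedge d\omega_u=0$. We have
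\begin{equation}\label{e-domega}
d\omega_u=-i\theta\wedge\bigl(P_1u\,\theta^1+P_\bo u\,\theta^\bo\bigr),\qquad q(u)=-\int_X\ol{\omega_u}\wedge d\omega_u.
\end{equation}
\end{lem}

\begin{proof}
The first two conditions mean that $\omega_u=u_\bo\theta^\bo+c\theta$ for some function $c$. Then
\[d\omega_u=(u_{\bo1}+ic)\theta^1\wedge\theta^\bo+(A_{11}u_\bo-c_1)\theta\wedge\theta^1+(u_{\bo0}-c_\bo)\theta\wedge\theta^\bo.\]
The third condition is thus $c=iu_{\bo1}$, and the formula for $d\omega_u$ follows from \eqref{e-def} and \eqref{e-pbar}. Finally, $\ol{\omega_u}\wedge d\omega_u=P_\bo u\cdot\ol{u_\bo}\,\theta\wedge d\theta$.
\end{proof}

\section{Microlocal analysis for the low energy space of $\Box_b$}\label{s-kohn}

We give $\Box_b$ its Gaffney extension. Let $S_1$ be its spectral projection for $[0,1]$, and put $\cH=\Ran S_1$. The following facts are known.

\begin{thm}\label{t-kohn}
\begin{enumerate}
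\item[(i)] {\rm(\cite[Theorem 1.3]{BE}, \cite[Theorem 1.7]{HM})} The spectrum of $\Box_b$ in $]0,\infty[$ consists of isolated eigenvalues of finite multiplicity, with smooth eigenfunctions.
\item[(ii)] {\rm(\cite{BdM,Bu,Ko})} $X$ is embeddable if and only if $0$ is isolated in $\Spec\Box_b$.
\item[(iii)] {\rm(\cite[\S25]{BG}; see \cite[Theorem 4.1]{T24})} There are $\Td S\in\Psi^0_H$ and $\Td G\in\Psi_H^{-2}$ with
\begin{gather*}
\Td G\Box_b+\Td S\equiv\Box_b\Td G+\Td S\equiv I,\qquad\Td S\equiv\Td S^*\equiv\Td S^2,\\
\Td S\Box_b\equiv0,\qquad\ddbar_b\Td S\equiv0.
\end{gather*}
\item[(iv)] {\rm(\cite[Theorem 1.5 and \S4]{HM})} Near each point of the diagonal,
\[S_1(x,y)\equiv\int_0^\infty e^{i\varphi(x,y)t}a(x,y,t)\,dt.\]
Here $\varphi$ is smooth, ${\rm Im\,}\varphi\geq0$, $\varphi(x,y)=-\ol\varphi(y,x)$, $\varphi$ vanishes exactly on the diagonal, and $d_x\varphi|_{x=y}=\theta(x)$ with our sign conventions. The symbol $a\sim\sum_{j\geq0}a_j(x,y)t^{1-j}$ is classical, and $a_0(x,x)>0$.
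\end{enumerate}
\end{thm}

\begin{lem}\label{l-S1}
We have $S_1\equiv\Td S$. The operators $\ddbar_bS_1$, $\Pa S_1$, $\Pa\ol S_1$, $S_1\ol S_1$ and $\ol S_1S_1$ are smoothing.
\end{lem}

\begin{proof}
Put $K=\Td G\Box_b+\Td S-I\equiv0$. For $k\geq1$, the operator $\Box_b^kS_1$ is bounded on $L^2$, and
\[\Box_b^kS_1=\Td G\Box_b^{k+1}S_1+(\Td S-K)\Box_b^kS_1,\qquad(\Td S-K)\Box_b^k\equiv0.\]
By induction on $s$, all these operators map $L^2$ continuously to $H^s$ for every $s$. The spectral theorem gives a bounded operator $G_1$ with $\Box_bG_1=I-S_1$. Hence
\[S_1-\Td S=(\Td G\Box_b-K)S_1-\Td S\Box_bG_1\]
maps $L^2$ continuously to every $H^s$. So does its adjoint, since $\Td S^*\equiv\Td S$. By duality and interpolation, $S_1-\Td S$ maps $H^{-s}$ to $H^s$ for every $s$, so it is smoothing.

It follows that $\ddbar_bS_1\equiv0$. Then $\Pa S_1\equiv0$, and $\Pa\ol S_1\equiv0$ by conjugation. By Theorem~\ref{t-kohn}(iv), the wave front relation of $S_1$ lies in the diagonal of $\{t\theta;\,t>0\}$, and that of $\ol S_1$ lies in the diagonal of $\{t\theta;\,t<0\}$. The two products are therefore smoothing, as in \cite[Lemma 4.2]{Hs}.
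\end{proof}

In particular, $\cH$ and $\ol\cH$ are contained in $\Dom\Pa$, and $\ddbar_bf$ is smooth for $f\in\cH$. Lemma~\ref{l-bochner} extends to $f,g\in\cH$. Indeed, if smooth functions $f_j$ converge to $f$ in $L^2$, then the functions $S_1f_j$ are smooth and converge to $f$ in $L^2$, while $\ddbar_bS_1f_j\to\ddbar_bf$ in $C^\infty$.

We can now prove the main estimate.

\begin{prop}\label{p-key}
There is a closed subspace $\cH_0\subset\cH$ of finite codimension, containing $\Ker\ddbar_b$, such that
\begin{equation}\label{e-key}
q(f+\ol g)\leq-2\bigl(\norm{\ddbar_bf}^2+\norm{\ddbar_bg}^2\bigr),\qquad f,g\in\cH_0.
\end{equation}
\end{prop}

\begin{proof}
For a smooth $(0,1)$ form $\alpha$, put $\mathcal E(\alpha)=\norm{\alpha_{\bo,1}}^2+\norm{\alpha_{\bo,\bo}}^2$. Then
\[\mathcal E(\ddbar_bf)=\norm{\Box_bf}^2+\norm{f_{\bo\bo}}^2.\]
Let $f,g\in\cH$ and $C_0=\max\abs A+\max\abs R$. Since $\Pa$ is real and self-adjoint,
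\[q(f+\ol g)=q(f)+q(g)+2\,{\rm Re}\,\ip{\Pa f}{\ol g}.\]
By Lemma~\ref{l-bochner} and the Cauchy--Schwarz inequality, $q(f+\ol g)\leq b(f)+b(g)$, where
\begin{align*}
b(f)&=3\norm{\Box_bf}^2-\norm{f_{\bo\bo}}^2+C_0\norm{\ddbar_bf}^2\\
&=4\norm{\Box_bf}^2-\mathcal E(\ddbar_bf)+C_0\norm{\ddbar_bf}^2.
\end{align*}
On $\cH$ we have $\norm{\Box_bf}^2\leq\ip{\Box_bf}f=\norm{\ddbar_bf}^2$. Thus
\begin{equation}\label{e-b}
b(f)\leq(4+C_0)\norm{\ddbar_bf}^2-\mathcal E(\ddbar_bf).
\end{equation}

The vector fields ${\rm Re\,}Z_1$, ${\rm Im\,}Z_1$ and their bracket span $TX$. Hence the standard subelliptic estimate
\[\norm\alpha_{1/2}^2\leq C\bigl(\mathcal E(\alpha)+\norm\alpha^2\bigr)\]
holds for all smooth $(0,1)$ forms. Let $\mathcal F$ be the span of a sufficiently large finite number of the first eigenforms of an elliptic Laplacian on this line bundle. The estimate then gives
\[\mathcal E(\alpha)\geq(6+C_0)\norm\alpha^2\qquad\text{for all smooth }\alpha\perp\mathcal F.\]
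Put $\cH_0=\{f\in\cH;\,\ddbar_bf\perp\mathcal F\}$. This subspace is closed, contains $\Ker\ddbar_b$, and has codimension at most $\dim\mathcal F$. On it, \eqref{e-b} gives $b(f)\leq-2\norm{\ddbar_bf}^2$.
\end{proof}

\section{A Hodge decomposition for $\Pa$ and the proof of Theorem~\ref{t-main}}\label{s-hodge}

For $\Lambda>0$, put $\Pi_\Lambda=E([-\Lambda,\Lambda])$ and $N_\Lambda=\int_{\abs t>\Lambda}t^{-1}dE(t)$. We use the following results of Takeuchi \cite[Theorems 1.1, 1.2, 4.8, 4.9 and Proposition 4.6]{T24}. They do not require embeddability.

\begin{thm}\label{t-tak}
The operator $\Pa$ is self-adjoint. Its nonzero spectrum consists of isolated eigenvalues of finite multiplicity, with smooth eigenfunctions. For every $\Lambda>0$,
\[\Pi_\Lambda\in\Psi_H^0,\qquad N_\Lambda\in\Psi_H^{-4},\qquad\Pa\Pi_\Lambda\equiv0,\qquad\Pi_\Lambda-\Td S-\ol{\Td S}\in\Psi_H^{-1}.\]
\end{thm}

We first give an explicit form of the lower bound of \cite[Theorem 1.2]{T26}.

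\begin{lem}\label{l-lower}
$\Spec\Pa\subset[-\frac14\max\abs A^2,\infty[$.
\end{lem}

\begin{proof}
By Theorem~\ref{t-tak}, it suffices to consider a smooth $u\neq0$ with $\Pa u=\mu u$ and $\mu\neq0$. Note that $\ddbar_bu\neq0$, since $\Pa$ annihilates CR functions. Put $w=\Box_bu$, so that $P_1u=-w_1+iA_{11}u_\bo$. Then
\begin{align*}
\mu\norm{\ddbar_bu}^2=\ip{\Pa u}w&=\int(w_1-iA_{11}u_\bo)\ol{w_1}\\
&\geq\int\bigl(\abs{w_1}^2-\abs A\abs{u_\bo}\abs{w_1}\bigr)\geq-\frac14\int\abs A^2\abs{u_\bo}^2.\qedhere
\end{align*}
\end{proof}

From now on we fix $\Lambda=1+\frac14\max\abs A^2$. Then $\Pi_\Lambda=E(]-\infty,\Lambda])$, and the spectral theorem gives
\begin{equation}\label{e-split}
0\leq q(v)-q(\Pi_\Lambda v)\leq\Lambda^{-1}\norm{\Pa v}^2,\qquad v\in\Dom\Pa.
\end{equation}

\begin{lem}\label{l-fredholm}
We have $\Pi_\Lambda\equiv S_1+\ol S_1$. The following map is Fredholm:
\[\Phi:\cH\oplus\ol\cH\to\Ran\Pi_\Lambda,\qquad\Phi(f,\ol g)=\Pi_\Lambda(f+\ol g).\]
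\end{lem}

\begin{proof}
Put $\Sigma=S_1+\ol S_1$. Lemma~\ref{l-S1} gives $\Sigma^2\equiv\Sigma$ and $\Pi_\Lambda\Sigma=\Sigma-N_\Lambda\Pa\Sigma\equiv\Sigma$. Taking adjoints, $\Sigma\Pi_\Lambda\equiv\Sigma$. So $F=\Pi_\Lambda-\Sigma$ satisfies $F^2\equiv F$. Since $F\in\Psi_H^{-1}$, we get $F\equiv F^k\in\Psi_H^{-k}$ for every $k$, and hence $F\equiv0$.

Let $\Phi'u=(S_1u,\ol S_1u)$ for $u\in\Ran\Pi_\Lambda$. We have
\[\Pi_\Lambda\Sigma\equiv\Pi_\Lambda,\qquad S_1\Pi_\Lambda S_1\equiv S_1,\qquad S_1\Pi_\Lambda\ol S_1\equiv0,\]
together with the conjugate relations. Thus $\Phi\Phi'-I$ and $\Phi'\Phi-I$ are compact.
\end{proof}

\begin{thm}\label{t-codim}
The space $\Ker\ddbar_b+\Ker\pr_b$ has finite codimension in $\Ran E([0,\Lambda])$.
\end{thm}

\begin{proof}
Put $V=\Ran E([0,\Lambda])$ and $W=\Phi(\cH_0\oplus\ol{\cH_0})$. By Lemma~\ref{l-fredholm}, $W$ has finite codimension in $\Ran\Pi_\Lambda$. Hence $V\cap W$ has finite codimension in $V$.

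Let $u\in V\cap W$, and write $u=\Pi_\Lambda(f+\ol g)$ with $f,g\in\cH_0$. By \eqref{e-split} and \eqref{e-key},
\[0\leq q(u)\leq q(f+\ol g)\leq-2\bigl(\norm{\ddbar_bf}^2+\norm{\ddbar_bg}^2\bigr).\]
So $f$ and $g$ are CR functions. Then $f+\ol g\in\Ker\Pa$, and $u=f+\ol g$. We have shown that $V\cap W\subset\Ker\ddbar_b+\Ker\pr_b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-main}]
We have
\[\Ker\ddbar_b+\Ker\pr_b\subset\cP_0\subset\cP\subset\Ker\Pa\subset\Ran E([0,\Lambda]).\]
Theorem~\ref{t-codim} therefore proves (iii), and it shows that $E(]0,\Lambda])$ has finite rank. Together with Lemma~\ref{l-lower}, this proves (i).

The range of $E(]0,\Lambda])$ is spanned by finitely many smooth eigenfunctions. Hence $\Pi_{\leq0}\equiv\Pi_\Lambda\equiv S_1+\ol S_1$ and $N\equiv N_\Lambda$. In particular $\Pi_{\leq0}\in\Psi_H^0$, $N\in\Psi_H^{-4}$ and $\Pa\Pi_{\leq0}\equiv0$. The identity $\Pa N+\Pi_{\leq0}=I$ follows from the spectral theorem, and \eqref{e-fio} follows from Theorem~\ref{t-kohn}(iv).
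\end{proof}

\section{Spectral theory for $\Pa$ and embeddability}\label{s-spec}

\begin{proof}[Proof of Theorem~\ref{t-equiv}]
The implication (a)$\Rightarrow$(b) is \cite[Theorem 1.1]{T20}, and (b)$\Rightarrow$(c) is trivial.

(c)$\Rightarrow$(a). Suppose that $X$ is not embeddable. By Theorem~\ref{t-kohn}(ii), $\cH\cap(\Ker\ddbar_b)^\perp$ is infinite dimensional, and hence so is $\cH_0\cap(\Ker\ddbar_b)^\perp$. By \eqref{e-key} with $g=0$, the form $q$ is negative definite on the latter space. So $E(]-\infty,0[)$ is injective on it, and therefore has infinite rank. By Theorem~\ref{t-tak}, (c) fails.

(c)$\Leftrightarrow$(d). A self-adjoint operator has closed range exactly when $0$ is not an accumulation point of its spectrum. By Theorem~\ref{t-main}(i), the positive spectrum of $\Pa$ does not accumulate at $0$, and the negative spectrum is bounded. By Theorem~\ref{t-tak}, the negative spectrum thus accumulates at $0$ exactly when (c) fails.

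(d)$\Rightarrow$(e). Take $m=0$.

(e)$\Rightarrow$(c). We may assume that $m>0$. If (c) fails, there are smooth $u_j$ with $\norm{u_j}=1$, $\Pa u_j=-\mu_ju_j$ and $0<\mu_j\to0$. Since $\Pa\Pi_\Lambda$ is smoothing, $\mu_j\norm{u_j}_{4m}$ is bounded. Interpolation gives $\norm{u_j}_m\leq C\mu_j^{-1/4}$. Using (e), we get
\[1\leq C\norm{u_j}_m\norm{u_j}_{-m}\leq C'\mu_j\norm{u_j}_m^2\leq C''\mu_j^{1/2},\]
which is absurd.

(c)$\Leftrightarrow$(f). By Theorem~\ref{t-main}(ii), condition (f) says that the projection $\Pi_{\leq0}-\Pi=E(]-\infty,0[)$ is smoothing. A smoothing projection has finite rank. The converse holds here because the eigenfunctions are smooth.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-eigen}]
The two sequences are infinite by Theorems~\ref{t-kohn} and~\ref{t-equiv}. The numbers $-\mu_j$ are eigenvalues of the self-adjoint smoothing operator $\Pa\Pi_\Lambda$, so they decay faster than every power of $j$. Let $e_j$ be orthonormal eigenfunctions with $\Box_be_j=\lambda_je_j$. Choose $d$ at least as large as the codimension of $\cH_0$ in $\cH$ and the codimension of $\Ran\Phi$ in $\Ran\Pi_\Lambda$.

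The space $V_j=\cH_0\cap{\rm span}\{e_1,\dots,e_{j+d}\}$ has dimension at least $j$. For $f,g\in V_j$, \eqref{e-key} gives
\[q(f+\ol g)\leq-2\lambda_{j+d}\bigl(\norm f^2+\norm g^2\bigr)\leq-\lambda_{j+d}\norm{f+\ol g}^2.\]
The first inequality shows that the sum $V_j+\ol{V_j}$ is direct, so its dimension is at least $2j$. The min-max principle now gives $\mu_{2j}\geq\lambda_{j+d}$.

For the upper bound, let $W_j$ be the space of pairs $(f,\ol g)\in(\Ker\Phi)^\perp$ such that $f$ and $g$ are orthogonal to $e_1,\dots,e_{j-1}$. Then $\Phi(W_j)$ has codimension at most $2(j-1)+d$ in $\Ran\Pi_\Lambda$. Take $(f,\ol g)\in W_j$, and put $v=f+\ol g$ and $u=\Pi_\Lambda v$. The constants below do not depend on $j$. Since $\Phi$ is Fredholm, $\norm f^2+\norm g^2\leq C\norm u^2$. By \eqref{e-split}, Lemma~\ref{l-bochner} and \eqref{e-def},
\[-q(u)\leq\abs{q(v)}+\Lambda^{-1}\norm{\Pa v}^2\leq C\bigl(\norm{\ddbar_bf}_3^2+\norm{\ddbar_bg}_3^2\bigr).\]
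We have $\norm{\ddbar_bf}^2\leq\lambda_j\norm f^2$. We also have $\norm{\ddbar_bf}_{3/\varepsilon}\leq C_\varepsilon\norm f$, because $\ddbar_bS_1$ is smoothing. Interpolation gives $\norm{\ddbar_bf}_3^2\leq C_\varepsilon\lambda_j^{1-\varepsilon}\norm f^2$, and the same holds for $g$. Thus $-q(u)\leq C_\varepsilon\lambda_j^{1-\varepsilon}\norm u^2$ on $\Phi(W_j)$. By min-max, $\mu_{2j-1+d}\leq C_\varepsilon\lambda_j^{1-\varepsilon}$. Replacing $j$ by $j-d$ gives \eqref{e-eigen}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c-closed}]
Let $T^{1,0}X$ be the limit structure, with contact form $\theta$ and Reeb field $T$. Fix $u\in C^\infty(X)$. Let $\beta$ be the one-form which vanishes on $T$ and on $T^{1,0}X$ and agrees with $du$ on $T^{0,1}X$. Then $\omega_u=\beta+c\theta$, where $c\,\theta\wedge d\theta=-\theta\wedge d\beta$. By \eqref{e-domega} and Stokes' theorem,
\begin{equation}\label{e-c1}
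q(u)=\int_X\abs c^2\,\theta\wedge d\theta-\int_X\ol\beta\wedge d\beta.
\end{equation}
This computation uses only that $T$ is transverse to $\Ker\theta$.

For the approximating structures, normalize the contact forms by $\theta_k(T)=1$, and define $\beta_k$ as above with the same $T$. Then $\theta_k\to\theta$ and $\beta_k\to\beta$ in $C^1$, and $\theta_k$ has positive Levi form for large $k$. By \eqref{e-c1}, $q_k(u)\to q(u)$. Each $q_k(u)$ is nonnegative by \cite{T20}, so $q(u)\geq0$ for every smooth $u$. Since eigenfunctions with negative eigenvalue are smooth, $\Pa\geq0$. Now apply Theorem~\ref{t-equiv}.
\end{proof}

\section{Examples and the proof of Theorem~\ref{t-ex}}\label{s-ex}

\subsection{Deformations of the sphere}
On the standard sphere $S^3\subset\C^2$, take the unitary frame $Z=\ol z_2\pr_{z_1}-\ol z_1\pr_{z_2}$. The Reeb field $T$ generates the rotations $z\mapsto e^{it}z$. We have $[T,Z]=-2iZ$, $R=2$ and $\omega_1{}^1=-2i\theta$.

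\begin{proof}[Proof of Theorem~\ref{t-ex}(i)]
Fix a smooth function $\chi=\chi(\abs{z_1}^2)$ with values in $[0,1]$, equal to $0$ near $z_1=0$ and to $1$ for $\abs{z_1}^2\geq\frac12$. For $k\geq1$ and small $t>0$, put
\[\phi=\chi\cdot(\ol z_1/z_1)^{k-1},\qquad\ol Z_t=\frac{\ol Z+t\phi Z}{\sqrt{1-t^2\abs\phi^2}}.\]
This is a unitary frame of a CR structure with the same contact form. We have
\[[T,\ol Z+t\phi Z]=2i(\ol Z+t\phi Z)-i(2k+2)t\phi Z.\]
The torsion is, up to sign, the $Z_t$ component of $[T,\ol Z_t]$. Hence $\max\abs{A_t}=(2k+2)t/(1-t^2)$.

Take $f=z_1^k$ and $h=k\ol z_1^{\,k-1}\ol z_2$. Then $\ol Z_tf=t\chi h+O(t^3)$ in $C^\infty$. For fixed $k$, \eqref{e-bochner} gives
\[q_t(f)=t^2\bigl(2\norm{Z(\chi h)}^2-\norm{\ol Z(\chi h)}^2-2\norm{\chi h}^2\bigr)+O(t^3).\]
Now $Zh=0$. From $\Box_b-\ol\Box_b=iT$ we get $\norm{\ol Zh}^2=k\norm h^2$ and $\norm h^2=\norm{Zf}^2=k\norm f^2$. As $k\to\infty$, the $C^1$ norm of $(1-\chi)h$ decays exponentially, whereas $\norm f^2$ is a constant multiple of $1/(k+1)$. Therefore
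\[\lim_{k\to\infty}\lim_{t\to0}\frac{q_t(f)}{\max\abs{A_t}^2\norm f^2}=-\lim_{k\to\infty}\frac{k(k+2)}{(2k+2)^2}=-\frac14.\qedhere\]
\end{proof}

\subsection{Tubes over plane curves}
The other examples are quotients of tubes. Torus quotients of this kind were studied by Barrett \cite{Ba} and by Ho and Takeuchi \cite{HT}.

Let $\gamma:\R\to\R^2$ be real analytic, with $\det(\gamma',\gamma'')>0$. On $\R_s\times\R^2_y$, put
\[z=\gamma(s)+iy\in\C^2,\qquad\ol L=\pr_s+i\gamma'(s)\cdot\pr_y.\]
The field $\ol L$ spans the $(0,1)$ bundle of a strongly pseudoconvex CR structure, and $\ol Lz=0$, $\ol L\ol z=2\gamma'$. We use the contact form $\theta=\pm(\gamma_1'dy_2-\gamma_2'dy_1)$, with the sign that makes the Levi form positive. The volume form is $\det(\gamma',\gamma'')\,ds\,dy$. The dot product below is complex bilinear.

\begin{lem}\label{l-tube}
\begin{enumerate}
\item[(i)] Let $k,l\in\R^2$ be linearly independent, and let $v(s)$ satisfy $v'=e^{2k\cdot\gamma}\,l\cdot\gamma'$. Then $u=e^{-k\cdot z}v(s)$ satisfies $\Pa u=0$, and $P_\bo u$ vanishes nowhere.
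\item[(ii)] Let $u=U(s)e^{ik\cdot y}$ be a distribution with $P_1u=P_\bo u=0$. If $k\neq0$, then $U\in{\rm span}\{e^{k\cdot\gamma},e^{-k\cdot\gamma}\}$. If $k=0$, then $U\in{\rm span}\{1,\gamma_1,\gamma_2\}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Put $\omega=\frac12e^{k\cdot\ol z}d(l\cdot\ol z)$. Then $\omega(L)=0$ and $\omega(\ol L)=e^{k\cdot\ol z}\,l\cdot\gamma'=\ol Lu$. Moreover,
\[d\omega=\tfrac12\det(k,l)e^{k\cdot\ol z}\,d\ol z_1\wedge d\ol z_2\]
is a nowhere vanishing multiple of $\theta\wedge\theta^\bo$. By Lemma~\ref{l-omega}, $\omega=\omega_u$, $P_1u=0$ and $P_\bo u\neq0$.

(ii) This is essentially contained in \cite[\S4]{HT}. The equation $P_1u=0$ is a third order ordinary differential equation for $U$ with nonvanishing leading coefficient. So $U$ is smooth. For $k=0$, the functions $1$, $\gamma_1={\rm Re\,}z_1$ and $\gamma_2={\rm Re\,}z_2$ are three independent solutions.

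Let $k\neq0$. The form $\omega_u$ is closed, and its Lie derivative along $Y=k\cdot\pr_y$ is $i\abs k^2\omega_u$. By Cartan's formula, $\omega_u=dh$ with $h=\omega_u(Y)/(i\abs k^2)$. This $h$ is a function of $s$ times $e^{ik\cdot y}$. The equations $Lh=0$ and $\ol L(u-h)=0$ then show that $h\in\C e^{-k\cdot\ol z}$ and $u-h\in\C e^{k\cdot z}$.
\end{proof}

To obtain $\det(\gamma',\gamma'')>0$, we use the familiar device of adding a small, rapidly traversed circle to a curve.

\begin{proof}[Proof of Theorem~\ref{t-ex}(ii)]
Let $\nu$ be a large integer and $\delta=\nu^{-2/3}$. Put
\[\gamma_1=\cos s+\delta\cos\nu s,\qquad\gamma_2'=\delta\nu\cos\nu s-h,\]
where $h$ is the orthogonal projection, in $L^2(\R/2\pi\Z)$, of $\delta\nu\cos\nu s$ onto the span of $e^{2n\gamma_1}$, $1\leq n\leq m$. By construction,
\begin{equation}\label{e-periods}
\int_0^{2\pi}e^{2n\gamma_1}\gamma_2'\,ds=0,\qquad1\leq n\leq m.
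\end{equation}

As $\nu\to\infty$, the Gram matrix of the functions $e^{2n\gamma_1}$ tends to that of the functions $e^{2n\cos s}$, which is invertible. Replacing $\gamma_1$ by $\cos s$ and integrating by parts, we find
\[\int_0^{2\pi}e^{2n\gamma_1}\delta\nu\cos\nu s\,ds=O(\delta^2\nu)+O(\delta)=O(1).\]
Hence $h=O(1)$ and $h'=O(\delta\nu)$. It follows that
\[\gamma'=\delta\nu(-\sin\nu s,\cos\nu s)+O(1),\qquad\gamma''=-\delta\nu^2(\cos\nu s,\sin\nu s)+O(\delta\nu).\]
So $\det(\gamma',\gamma'')=\delta^2\nu^3+O(\delta\nu^2)>0$ for large $\nu$.

Since $\gamma'$ is periodic, the CR structure and $\theta$ descend to $X=\R^3/2\pi\Z^3$. Apply Lemma~\ref{l-tube}(i) with $k=(n,0)$ and $l=(0,1)$. By \eqref{e-periods}, the resulting functions $u_1,\dots,u_m$ descend to $X$. They and their conjugates lie in $\Ker\Pa\setminus\cP$, and they have distinct frequencies in $y_1$. The closed space $\cP$ is invariant under translations in $y$, so it contains the Fourier components of its elements. These $2m$ functions are therefore independent modulo $\cP$.
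\end{proof}

\subsection{Torus bundles}
Let $B=\left(\begin{smallmatrix}2&1\\1&1\end{smallmatrix}\right)$. Let $e_\pm$ be a positively oriented orthonormal basis with $Be_\pm=e^{\pm\ell}e_\pm$, $\ell>0$, and write $k_\pm=k\cdot e_\pm$. For $k\in\Z^2\setminus\{0\}$, both $k_+$ and $k_-$ are nonzero. So the vectors $B^nk$, $n\in\Z$, are distinct, and $\abs{B^nk}\geq c_ke^{\ell\abs n}$ with $c_k>0$.

Suppose that $\gamma(s+1)=B\gamma(s)$. Then the map $(s,y)\mapsto(s+1,By)$ preserves the CR structure and $\theta$. Let $X$ be the quotient of $\R\times(\R^2/2\pi\Z^2)$ by this map. A function on $X$ lifts to a series $u=\sum_ku_k(s)e^{ik\cdot y}$ with $u_{Bk}(s)=u_k(s+1)$. For $k\neq0$, Parseval's formula and the decay of Fourier coefficients give
\begin{equation}\label{e-decay}
\begin{split}
u\in L^2(X)&\ \Longrightarrow\ u_k\in L^2(\R),\\
u\in H^1(X)&\ \Longrightarrow\ e^{\ell\abs s}u_k\in L^2(\R),\\
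u\in C^\infty(X)&\ \Longrightarrow\ u_k=O(e^{-m\abs s})\text{ for every }m.
\end{split}
\end{equation}
Conversely, for $U\in L^2(\R)$ and $k\neq0$, the orthogonal series
\[\Theta_kU=\sum_{n\in\Z}U(s+n)e^{iB^nk\cdot y}\]
defines an element of $L^2(X)$ whose $k$-th coefficient is $U$. Its terms are the pullbacks of $Ue^{ik\cdot y}$ by the deck transformations. So if $\ddbar_b$ or $\Pa$ annihilates $Ue^{ik\cdot y}$, it also annihilates $\Theta_kU$.

\begin{proof}[Proof of Theorem~\ref{t-ex}(iv)]
For a large integer $\nu$, take
\[\gamma(s)=e^{\ell s}(\cos2\pi\nu s-1)e_++e^{-\ell s}(\sin2\pi\nu s-1)e_-.\]
Then $\det(\gamma',\gamma'')=(2\pi\nu)^3+O(\nu^2)>0$.

Let $k\in\Z^2$ with $k_\pm>0$. Both terms of $k\cdot\gamma$ are nonpositive, and the functions $\cos2\pi\nu s-1$ and $\sin2\pi\nu s-1$ have nondegenerate maxima. Hence $\int_n^{n+1}e^{2k\cdot\gamma}ds\leq Ce^{-\ell\abs n/2}$ for $n\in\Z$. So $\Theta_k(e^{k\cdot\gamma})$ is a nonzero $L^2$ CR function. The positive multiples of $k$ lie in distinct $B$-orbits, since $k_+k_-$ is constant on orbits. Thus $\Ker\ddbar_b$ is infinite dimensional.

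Now let $u\in\cP\cap H^1(X)$ and let $k\neq0$ be arbitrary. By Lemma~\ref{l-tube}(ii), $u_k=ae^{k\cdot\gamma}+be^{-k\cdot\gamma}$ with constants $a,b$. Put $c=2\pi^2\nu^2k_+\neq0$. As $n\to+\infty$,
\[u_k(n+e^{-\ell n/2}r)\to ae^{-cr^2}+be^{cr^2}\qquad\text{uniformly for }r\in[0,1].\]
Unless $a=b=0$, this gives $\int_n^{n+1}\abs{u_k}^2ds\geq c'e^{-\ell n/2}$ for large $n$, with $c'>0$. That contradicts \eqref{e-decay}. So $u=u_0$. This is a periodic combination of $1,\gamma_1,\gamma_2$, hence a constant.

By Theorem~\ref{t-main}(iii), it follows that $\Ker\Pa\cap H^1(X)$ is finite dimensional. Each of $\Pi$, $\tau$, $\tau_0$ maps $C^\infty(X)$ onto a dense subspace of an infinite dimensional subspace of $\Ker\Pa$. This image cannot lie in $H^1(X)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t-ex}(iii)]
Fix $k\in\Z^2$ with $k_\pm>0$. We look for $\gamma$ in the form $(\xi/k_+)e_++(\eta/k_-)e_-$, and we put $\psi=k\cdot\gamma=\xi+\eta$. For positive integers $p,\nu$, and for $0\leq\delta\leq\frac14$ and $r\in[-1,1]$, set
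\begin{gather*}
x(s)=\cos2\pi ps+\delta\cos2\pi\nu s,\qquad c=\sup_{t\geq s}\Bigl(x(t)+\frac{x(t)-x(s)}{2e^{\ell(t-s)}-1}\Bigr),\\
\xi(s)=e^{\ell s}(x(s)-c),\qquad\eta(s)=e^{-\ell s}(r\sin2\pi ps+\delta\sin2\pi\nu s-4).
\end{gather*}
We have $c>\max x$, so by periodicity the supremum is attained at some pair $(s_0,t_0)$. The number $c$ differs from its value for $\delta=0$ by at most $3\delta$, and that value tends to $3$ as $p\to\infty$. So for large $p$ and small $\delta$ we have $\xi\leq-e^{\ell s}$, $\eta\leq-e^{-\ell s}$ and $\psi\leq-e^{\ell\abs s}$. The definitions also give
\begin{equation}\label{e-ratio}
2\xi(t)\leq\xi(s)\ \ (t\geq s),\qquad2\xi(t_0)=\xi(s_0),\qquad2\eta(t)\leq\eta(s)\ \ (t\leq s).
\end{equation}

\emph{Choice of the parameters.} Put $J(r)=\int_\R e^{2\psi}\eta'\,ds$. For $\delta=0$ and $p\to\infty$, averaging over the fast variable shows that $J(r)/p$ tends to
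\[r\int_\R e^{-\ell s}\int_0^{2\pi}\cos\vartheta\,\exp\bigl(2e^{\ell s}(\cos\vartheta-3)+2e^{-\ell s}(r\sin\vartheta-4)\bigr)\,d\vartheta\,ds.\]
The inner integral is positive, as one sees by pairing $\vartheta$ with $\pi-\vartheta$. Fix a large $p$ such that $J(-1)<0<J(1)$ for $\delta=0$.

Now take $\delta=\nu^{-2/3}$, and let $\psi_0,\eta_0$ be the functions for $\delta=0$. The change in $J(r)$ is
\[\int_\R(e^{2\psi}-e^{2\psi_0})\eta'\,ds-\int_\R(e^{2\psi_0})'(\eta-\eta_0)\,ds=O(\delta^2\nu)+O(\delta),\]
which tends to $0$ as $\nu\to\infty$. Also $\xi'\eta''-\xi''\eta'=\delta^2(2\pi\nu)^3+O(\delta\nu^2)$, uniformly in $s$ and $r$. For large $\nu$, the intermediate value theorem therefore gives an $r$ with
\begin{equation}\label{e-choice}
J(r)=0,\qquad\xi'\eta''-\xi''\eta'>0.
\end{equation}
This fixes $\gamma$ and $X$.

\emph{An element of $\Ker\Pa$.} Put
\[U(s)=e^{-\psi(s)}\int_{-\infty}^se^{2\psi}\eta'\,dt=-e^{-\psi(s)}\int_s^\infty e^{2\psi}\eta'\,dt.\]
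For $s\geq0$, the function $\eta$ is bounded, and \eqref{e-ratio} gives $\abs{U(s)}\leq C\int_s^\infty\abs{\eta'}\,dt\leq C'e^{-\ell s}$. For $s\leq0$, the function $\xi$ is bounded. Writing $e^{2\psi}\eta'=\frac12(e^{2\psi})'-e^{2\psi}\xi'$ and using \eqref{e-ratio}, we get
\[\abs{U(s)}\leq\tfrac12e^{\psi(s)}+C\int_{-\infty}^s\abs{\xi'}\,dt\leq C'e^{\ell s}.\]
Thus $U\in L^2(\R)$. By Lemma~\ref{l-tube}(i) with $l=k_-e_-$, the function $u=\Theta_{-k}U$ belongs to $\Ker\Pa$.

\emph{Failure of smoothness.} Let $n\to+\infty$ and put $\rho=e^{\ell n}$. Since $\xi(t+n)=\rho\xi(t)$ and $\eta(t+n)=\eta(t)/\rho$,
\[U(s_0+n)=-\rho^{-1}\int_{s_0}^\infty e^{\rho(2\xi(t)-\xi(s_0))}\,e^{(2\eta(t)-\eta(s_0))/\rho}\,\eta'(t)\,dt.\]
On $[s_0,\infty[$, the phase $2\xi(t)-\xi(s_0)$ is nonpositive. It is negative at $s_0$, tends to $-\infty$, and vanishes at $t_0$. Each of its zeros is a local maximum of $\xi$, where \eqref{e-choice} forces $\xi''<0$ and $\eta'>0$. So there are finitely many zeros, and their contributions have the same sign. Laplace's method gives
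\begin{equation}\label{e-slow}
U(s_0+n)\sim-c'e^{-3\ell n/2},\qquad c'>0.
\end{equation}

Suppose that $u-f$ is smooth for some $f\in\cP$. By Lemma~\ref{l-tube}(ii), $f_{-k}=ae^\psi+be^{-\psi}$, and $b=0$ because $f_{-k}\in L^2(\R)$. Since $\psi\leq-e^{\ell\abs s}$, \eqref{e-decay} shows that $U=O(e^{-m\abs s})$ for every $m$. This contradicts \eqref{e-slow}. Hence neither $(\Pi-\tau)u=u-\tau u$ nor $(\Pi-\tau_0)u=u-\tau_0u$ is smooth.
\end{proof}

\end{document}
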